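# A Stochastic Cutting-Plane Method for Minimizing a Sum of Non-Smooth Functions at the Cost of One

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimization of an average of $m$ arbitrary convex functions of $d$ variables, where each oracle call concerns a single function. Without smoothness or special structure, the standard route to a linear rate is the cutting-plane method. It consults every function at every step and makes $O(md\log(1/\varepsilon))$ calls. We give a randomized method that makes $\widetilde O((d+md^{3/4})\log(1/\varepsilon))$ calls. For $m\le d^{1/4}$ the whole sum therefore costs as much as one of its terms, up to logarithmic factors, and this is optimal. No smoothness, strong convexity, sparsity or error bound is assumed. The result extends to composite problems with many proximable terms, including constraints. We also show that every deterministic method needs $\Omega(d\sqrt m)$ calls. The analysis rests on two tools: a cutting-plane method that dilates space around a Steiner point, and a Gaussian measure of infeasibility that dilations cannot increase.

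## 1 Introduction

Our subject is the finite-sum problem
$$\min_{x\in\mathcal X}\ g(x):=\frac1m\sum_{j=1}^m g_j(x),\tag{1}$$
where $\mathcal X\subset\mathbb R^d$ is a known convex body and the $g_j$ are convex. A call to the oracle of $g_j$ returns its value and a subgradient at one point. We also treat the composite problem
$$\min_{x\in\mathbb R^d}\ F(x):=f(x)+\frac1m\sum_{j=1}^m g_j(x)+R(x),\tag{2}$$
where $f$ is smooth and the other terms are accessed through proximal operators.

Mishchenko and Richtárik [1] solve (2) with one randomly chosen $g_j$ per iteration, and a central aim of their work is linear convergence on non-smooth problems. They obtain it when $f$ is strongly convex, $R\equiv0$, and the $g_j$ have suitable linear structure. For general $g_j$ their rates are sublinear, as every dimension-free rate must be [2]. Cutting-plane methods [3, 4] converge linearly on all convex problems, but they evaluate the whole sum about $d$ times per digit of accuracy. We ask whether sampling the terms can remove the resulting factor $m$.

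**Applications.** Our bound is optimal when there are many variables and a moderate number of complicated terms. Examples include models with several non-separable regularizers or constraints, sums of Lovász extensions of submodular functions, and distributed learning in which $g_j$ is the entire loss held by machine $j$.

**Variance reduction.** For smooth strongly convex sums with condition number $\kappa$, variance reduction replaces the product $m\kappa$ by the sum $m+\kappa$ [5, 6]. For non-smooth problems solved to high accuracy, the dimension takes the role of $\kappa$. We show that the product $md$ can be split as well: our leading factor is $O(d+m^4)$.

## 2 Summary of Contributions

After an epigraph lifting, (1) asks for a good point in an intersection of $m$ convex sets. A cutting-plane method needs only about $d$ cuts per digit. The factor $m$ is the price of finding a violated set. If many sets are violated, sampling finds one cheaply. If few are violated, our method proceeds anyway, spends part of a safety margin on those sets, and samples them more often until the margin recovers.

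Throughout, $\widetilde O$ hides powers of $\log d$ and $\log\log(1/\varepsilon)$.

**A sum at the cost of one term.** Problem (1) can be solved with $\widetilde O((d+md^{3/4})\log(1/\varepsilon))$ calls (Theorem 2). Up to logarithms, this saves a factor $\min\{m,d^{1/4}\}$ over the cutting-plane method. For $m\le d^{1/4}$ it matches the lower bound for a single function.

**Arbitrary proximable terms.** The same bound holds for (2), under the optimality assumption of [1] and with no structure imposed on $g_j$ or $R$ (Corollary 1).

**Randomization is necessary.** Deterministic methods need $\Omega(d\sqrt m)$ calls, even with proximal operators (Theorem 3).

**Table 1.** Oracle calls needed for (1) at relative accuracy $\varepsilon$.

| Method | Setting | Calls |
|---|---|---|
| Smoothing and variance reduction [2] | Lipschitz terms, proximal oracle | $O(m\log\frac1\varepsilon+\frac{\sqrt m}{\varepsilon})$ |
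| Cutting planes [3, 4] | General | $O(md\log\frac d\varepsilon)$ |
| Dong et al. [7] | $g_j$ depends on $d_j$ coordinates | $O(\sum_jd_j\log\frac{md}\varepsilon)$ |
| **Theorem 2** | General | $\widetilde O((d+md^{3/4})\log\frac1\varepsilon)$ |
| Lower bound [8, 9] | Already for $m=1$, $\varepsilon\le 1/d$ | $\Omega(d\log\frac1\varepsilon)$ |

**Related work.** The closest result is that of Dong et al. [7], who choose adaptively which term to query. As they note, their bound equals the cutting-plane bound when the terms depend on all coordinates. We know of no published improvement in that case with logarithmic dependence on $1/\varepsilon$. Carmon et al. [10] reduce the number of passes needed to minimize a maximum of $m$ functions, at a cost polynomial in $1/\varepsilon$.

Several of our ingredients are borrowed.

- Space dilation is due to Shor [11].
- The fact that mean width pays for the movement of the Steiner point comes from nested convex body chasing [12]. We do not claim the use of such centers in optimization as new.
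- Levels and averaged iterates come from bundle-level methods [13, 14].
- Reweighting violated constraints goes back to Clarkson [15].
- Gaussian probes are standard in parallel non-smooth optimization [16, 17].
- Full passes triggered by a coin flip appear in [18].

The new elements are the analysis of dilations around the Steiner point, the margin functional of Section 5, and the accounting that connects them.

## 3 Preliminaries

**Gaussian inequalities.** Let $\mathbb B$ be the Euclidean unit ball, $\xi\sim\mathcal N(0,\mathbf I_d)$ and $\zeta\sim\mathcal N(0,1)$. We use three standard facts [19]. If $U$ is an $L$-Lipschitz function of $\xi$ and $s\ge0$, then

- (isoperimetry) $\mathbb P(U>t)\le\mathbb P(\zeta>b)$ implies $\mathbb P(U>t+Ls)\le\mathbb P(\zeta>b+s)$;
- (concentration) $\mathbb P(U>\mathbb EU+Ls)\le e^{-s^2/2}$;
- (Poincaré) $\operatorname{Var}U\le L^2$.

**Width and Steiner point.** A compact convex set $C$ with support function $h_C$ has Gaussian width and Steiner point
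$$w(C):=\mathbb E\,h_C(\xi),\qquad s(C):=\mathbb E\,\nabla h_C(\xi)=\mathbb E[\xi\,h_C(\xi)]\in C.$$
The width is monotone, translation invariant and positively homogeneous, and $\operatorname{diam}C\le\sqrt{2\pi}\,w(C)$.

An invertible matrix $\mathbf S$ defines the norm $\|v\|_{\mathbf S}:=\|\mathbf S^{-1}v\|$ and the corresponding distance $\operatorname{dist}_{\mathbf S}$. We write
$$w(Q,\mathbf S):=w(\mathbf S^{-1}Q),\qquad z(Q,\mathbf S):=\mathbf S\,s(\mathbf S^{-1}Q)\in Q.$$

**The lifted problem.** The algorithm works with the problem
$$\min\{\langle c,x\rangle:\ x\in P^0\cap K_1\cap\dots\cap K_m\}.\tag{3}$$
The body $P^0$ is known. Given $y$, the oracle of $K_j$ either confirms that $y\in K_j$, or rejects $y$ and returns $a\ne0$ with $\langle a,v\rangle\le\langle a,y\rangle$ for all $v\in K_j$. The lifting of (1) will satisfy the following normalization.

**Assumption 1.** We have $d\ge\max\{m,2\}$. Each $K_j$ is closed, convex and contains $\mathbb B$. The convex body $P^0$ contains $\frac1d\mathbb B$ and satisfies $w(P^0)\le2d$. The objective varies by at most $4$ on $P^0$.

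## 4 The Algorithm

The method keeps a feasible point $x$, a body $P$ containing the feasible set, a matrix $\mathbf S$, and a score $q_j$ for each set. Given a level $\ell$, define
$$\operatorname{low}(P):=\min_{y\in P}\langle c,y\rangle,\qquad Q:=P\cap\{y:\langle c,y\rangle\le\ell\}.$$
The point $x$ moves toward the target $z=z(Q,\mathbf S)$. To look a short way ahead in this direction, we query the random point
$$Y(\xi):=(1-\delta)x+\delta z+\delta(1+\delta)\mathbf S\xi.\tag{4}$$

Fix $\varepsilon\in(0,1/2]$. Let $C_0$ be a sufficiently large absolute constant, and let $A\ge1$ be the absolute constant of Lemma 3. The parameters are
$$\Lambda=\log\frac d\varepsilon,\qquad M=(C_0d\Lambda)^2,\qquad\lambda=10\sqrt{\log M},\qquad\alpha=\frac1{20\lambda^2},$$
$$\delta=\frac1{\sqrt d},\qquad\theta=\frac1{2m},\qquad\tau=\theta\delta,\qquad T=\Big\lceil\frac3\tau\Big\rceil,$$
$$\eta=10^{-7},\qquad\eta_0=\Big(\frac{\eta}{12A}\Big)^2,\qquad k=\Big\lceil\frac{\lambda^2}{\eta_0}\Big\rceil,\qquad\beta=\frac{\eta}{4A(4+\log m)}.$$

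---
**Algorithm 1** Stochastic Cutting-Plane Method

Start from $x=0$, $P=P^0$, $\mathbf S=\frac1{10}\mathbf I$ and $q_1=\dots=q_m=0$. At the beginning of each *epoch*, set
$$u=\langle c,x\rangle,\qquad\Delta=u-\operatorname{low}(P),\qquad\ell=u-\tfrac12\Delta,\qquad\ell_0=u-\tfrac34\Delta.$$
Repeat the following iteration until the epoch contains $T$ moves.

1. If $\operatorname{low}(P)>u-\varepsilon$, **return** $x$.
2. If $\operatorname{low}(P)>\ell_0$, *raise the level*: set $(\ell,\ell_0)=(u,u-\varepsilon)$.
3. Set $p_j=\frac1{2m}+\frac{e^{q_j}}{2\sum_ie^{q_i}}$ for all $j$.
4. With probability $1-\theta$, sample $j\sim p$, run Repair$(j)$, and keep its changes to $(P,\mathbf S)$.
5. Otherwise, perform an *audit*. For every $j$, run Repair$(j)$ on a separate copy of $(P,\mathbf S)$, record its output $V_j$, and discard the copy. If $\sum_jp_jV_j\le\beta$, make a *move*:
$$x\leftarrow(1-\tau)x+\tau z(Q,\mathbf S),\qquad\mathbf S\leftarrow(1+\tau)\mathbf S,\qquad q_j\leftarrow(1-\theta)\Big(q_j+\frac{\theta V_j}\beta\Big)\ \text{ for all }j.$$

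---
**Algorithm 2** Repair$(j)$

Set $z_0=z(Q,\mathbf S)$, $\mathbf S_0=\mathbf S$ and $n=0$. Repeat the following steps.

1. *Test.* Set $z=z(Q,\mathbf S)$ and query $K_j$ at $k$ independent points (4). If all lie in $K_j$, **return** $V=n+\|z-z_0\|_{\mathbf S_0}$.
2. Take a rejected point $Y$ and its normal $a$, scaled so that $\|\mathbf S^\top a\|=1$. If $\langle a,Y-z\rangle>3\lambda$, stop Algorithm 1 and report failure.
3. *Cut.* Set $P\leftarrow P\cap\{y:\langle a,y-z\rangle\le3\lambda\}$. If $\operatorname{low}(P)>\ell_0$, **return** $V=\infty$.
4. *Dilate.* With $e=\mathbf S^\top a$, set $\mathbf S\leftarrow\mathbf S(\mathbf I+\alpha ee^\top)^{-1}$ and $n\leftarrow n+1$.

---

An audit is abandoned as soon as its runs have made more than $m$ cuts in total. In that case $\sum_jp_jV_j>1/2>\beta$, so no move would have been made. An audit therefore performs at most $2m+1$ tests.

The output $V$ has two roles. When the repair is kept, $V$ measures progress, and the total progress is bounded. When the repair is discarded, $V$ bounds the margin that $K_j$ loses if we move without repairing it. So either sampling makes fast progress, or moving is safe on average over $j$. The scores turn this average guarantee into one for every $j$.

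## 5 Width and Margin

The first lemma says that a cut followed by a dilation barely increases the width, and that the width pays for the movement of the target.

**Lemma 1** (Proof in Appendix A.1). *Let $Q$ be a convex body with $w:=w(Q,\mathbf S)\le M$. Let $z=z(Q,\mathbf S)$ and let $e=\mathbf S^\top a$ be a unit vector. Put*
$$Q^+=Q\cap\{y:\langle a,y-z\rangle\le3\lambda\},\qquad\mathbf S^+=\mathbf S(\mathbf I+\alpha ee^\top)^{-1}.$$
*Then $w^+:=w(Q^+,\mathbf S^+)$ and $z^+:=z(Q^+,\mathbf S^+)$ satisfy*
$$w^+\le w+1,\qquad\|z^+-z\|_{\mathbf S}\le12\lambda\,(w-w^++1).$$

Repairing one set changes the norm for all the others, and we cannot afford to test them again. We therefore need a measure of infeasibility that survives dilations. Let $\varphi(t):=e^{t^2/2}-1$, and for a closed convex set $K$ define
$$\Phi_K(x,\mathbf S):=\mathbb E\,\varphi\Big(\tfrac1\delta\operatorname{dist}_{\mathbf S}(x+\delta\mathbf S\xi,K)\Big).$$
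A dilation shrinks the Gaussian cloud but lengthens distances. For this particular $\varphi$, the first effect always compensates for the second.

**Lemma 2** (Proof in Appendix A.2). *If $\Phi_K(x,\mathbf S)<\infty$, then $x\in\operatorname{int}K$, and for every unit vector $e$,*
$$\Phi_K\big(x,\mathbf S(\mathbf I+\alpha ee^\top)^{-1}\big)\le\Phi_K(x,\mathbf S).$$

Despite the fast growth of $\varphi$, the effect of a move is only linear in the expected violation.

**Lemma 3** (Proof in Appendix A.3). *There is an absolute constant $A\ge1$ with the following property. For any $z\in\mathbb R^d$, define $Y$ by (4) and put $\sigma=\frac1\delta\mathbb E\operatorname{dist}_{\mathbf S}(Y(\xi),K)$. If $\Phi_K(x,\mathbf S)\le\eta$ and $\theta\sigma\le\eta$, then*
$$\Phi_K\big((1-\tau)x+\tau z,(1+\tau)\mathbf S\big)\le(1-\theta)\Phi_K(x,\mathbf S)+\theta\Big(A\sigma+\frac\eta4\Big).$$

## 6 Convergence

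### 6.1 Intersections of convex sets

**Theorem 1** (Proof in Appendix B.1). *Under Assumption 1, with probability at least $0.99$, Algorithm 1 returns a feasible point of (3) whose value is within $\varepsilon$ of the optimum. The expected total number of calls to the $m$ oracles is*
$$O\big((d+m^2\sqrt d)\,\Lambda\log^4(d\Lambda)\big).$$

### 6.2 General finite sums

Lifting (1) and merging its terms into at most $\lceil d^{1/4}\rceil$ groups gives our main result.

**Theorem 2** (Proof in Appendix B.2). *Let $d\ge2$, $m\ge1$ and $\frac\rho d\mathbb B\subseteq\mathcal X\subseteq\rho\mathbb B$. Let $g_1,\dots,g_m:\mathbb R^d\to\mathbb R$ be convex, with $|g_j(x)-g_j(0)|\le H$ on $\rho\mathbb B$. For every $\varepsilon\in(0,1/2]$ there is a randomized method that, with probability at least $0.99$, returns $x\in\mathcal X$ with*
$$g(x)-\min_{\mathcal X}g\le\varepsilon H.$$
*Its expected total number of calls to the oracles of $g_1,\dots,g_m$ is*
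$$O\big((d+md^{3/4})\,\Lambda\log^4(d\Lambda)\big),\qquad\Lambda=\log(d/\varepsilon).$$

By John's theorem, every convex body satisfies the condition on $\mathcal X$ after an affine change of variables.

For comparison, minimizing one function that is $1$-Lipschitz in $\ell_\infty$ over $[-1,1]^d$ to error $\varepsilon'$ takes $\Omega(d\log(1/\varepsilon'))$ first-order calls, also for randomized methods [8, 9]. Take all $g_j$ equal to such a function, with $\rho=H=\sqrt d$. It follows that for $m\le d^{1/4}$ and $\varepsilon\le1/d$, the complexity of (1) is
$$\widetilde\Theta\big(d\log(1/\varepsilon)\big).$$

### 6.3 Composite problems with proximal oracles

For (2), a call returns either $f(x)$ and $\nabla f(x)$, or a proximal point of one non-smooth term together with the value of that term there. Write $D_f(x,x^*):=f(x)-f(x^*)-\langle\nabla f(x^*),x-x^*\rangle$.

**Corollary 1** (Proof in Appendix B.3). *Let $f$ be convex and $L$-smooth, and let $g_j$ and $R$ be proper, closed and convex. Suppose that*
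$$\nabla f(x^*)+\frac1m\sum_jy_j^*+r^*=0,\qquad y_j^*\in\partial g_j(x^*),\quad r^*\in\partial R(x^*),$$
*with known bounds $\|x^*\|\le\rho$ and $\|y_j^*\|,\|r^*\|\le G$. Then an expected number*
$$\widetilde O\Big((d+md^{3/4})\log\Big(2+\frac{L\rho^2+G\rho}\varepsilon\Big)\Big)$$
*of calls suffices to find points $x,x_0,\dots,x_m$ such that, with probability at least $0.99$,*
$$D_f(x,x^*)\le3\varepsilon,\qquad f(x)+\frac1m\sum_{j=1}^mg_j(x_j)+R(x_0)\le F(x^*)+\varepsilon,$$
$$\|x-x_0\|^2+\frac1m\sum_{j=1}^m\|x-x_j\|^2\le\frac{12\varepsilon^2}{G^2}.$$

The first inequality is the criterion used in [1]. If $f$ is $\mu$-strongly convex, it gives $\|x-x^*\|^2\le6\varepsilon/\mu$. When the $g_j$ are indicator functions, the last inequality bounds the constraint violations.

### 6.4 Deterministic methods must pay for $m$

**Theorem 3** (Proof in Appendix B.4). *Let $m,d\ge4$. Consider a deterministic method that makes at most $d\lfloor\sqrt m\rfloor/20$ calls, each of which may also return a proximal point and the value there. There is an instance of Theorem 2 with $\mathcal X=\sqrt d\,\mathbb B$ and $H=2d$ on which its error is at least $H/(2dm)$.*

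## 7 Implementation Details and Limitations

Our theorems count oracle calls, and computing $z(Q,\mathbf S)$ needs none. This point is the mean maximizer of a random linear function over the known set $Q$. Since $Q$ has diameter $O(M)$ in the norm $\|\cdot\|_{\mathbf S}$, an average of polynomially many maximizers is within distance $1$ of it with high probability. An error of this size adds $1$ to the offset in Lemma 1 and $2$ to each displacement, which affects only constants.

The arithmetic cost and the constants are large, so we do not propose the method as a practical replacement for that of [1]. Unlike that method, it also uses function values. Finally, we prove optimality only for $m\le d^{1/4}$, and we do not claim that the exponent $3/4$ is the best possible.

# Supplementary Material

## A Proofs of the Lemmas

For a unit vector $v$ we write $\xi_v=\langle v,\xi\rangle$, and $\partial_v$ denotes the derivative in direction $v$.

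### A.1 Proof of Lemma 1 (cut and dilation)

Work in the coordinates $\mathbf S^{-1}y$, and let $C=\mathbf S^{-1}Q$ and $C'=\mathbf S^{-1}Q^+$. Translate so that $s(C)=-3\lambda e$. Then
$$C'=C\cap\{y:\langle e,y\rangle\le0\},\qquad C\subseteq4M\,\mathbb B.$$

We will repeatedly discard an event $\{|\xi_v|>\lambda\}$, which has probability at most $2M^{-50}$. Every integrand below has $L^2$ norm at most $M^4$. By Cauchy–Schwarz, the resulting errors are below $1/100$, even after multiplication by $\lambda^2$. We denote such errors by $\iota$.

**The cut.** Let $h=h_{C'}$ and $\omega=w(C)-w(C')\ge0$. Since $h_C-h\ge0$, every unit vector $v$ satisfies
$$\langle v,s(C)-s(C')\rangle=\mathbb E[\xi_v\,(h_C-h)(\xi)]\le\lambda\omega+\iota.$$
Hence
$$\|s(C')-s(C)\|\le\lambda\omega+\iota.\tag{5}$$
As $\nabla h\in C'$, we have $\partial_eh\le0$ almost everywhere. Therefore
$$\mu:=\mathbb E|\partial_eh(\xi)|=-\langle e,s(C')\rangle\le3\lambda+\lambda\omega+\iota\le4\lambda(1+\omega).$$

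**The width after the dilation.** Let $\mathbf D_t=\mathbf I+tee^\top$ for $t\in[0,\alpha]$. The law of $\mathbf D_t\xi$ has density at most $\exp(t\xi_e^2)$ with respect to the law of $\xi$. This is at most $2$ when $|\xi_e|\le\lambda$, so
$$\mathbb E|(\partial_eh)(\mathbf D_t\xi)|\le2\mu+\iota.\tag{6}$$
Put
$$\psi(\xi)=h(\mathbf D_\alpha\xi)-h(\xi)=\int_0^\alpha\xi_e\,(\partial_eh)(\mathbf D_t\xi)\,dt.$$
By (6),
$$\mathbb E|\psi|\le2\alpha\lambda\mu+\iota\le8\alpha\lambda^2(1+\omega)+\iota\le\tfrac12(1+\omega).$$
Since $w^+=\mathbb E\,h(\mathbf D_\alpha\xi)=w-\omega+\mathbb E\psi$, we get $w^+\le w+\frac12-\frac\omega2$. This proves the first claim, and also gives
$$1+\omega\le2(w-w^++1).\tag{7}$$

**The target after the dilation.** In our coordinates, $z^+$ is the point $s^+=\mathbb E(\nabla h)(\mathbf D_\alpha\xi)$. By (6), $\langle e,s^+\rangle\in[-2\mu-\iota,0]$, so
$$|\langle e,s^+-s(C')\rangle|\le\mu+\iota.$$
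For a unit vector $v\perp e$, Gaussian integration by parts gives
$$\langle v,s^+-s(C')\rangle=\mathbb E[\xi_v\psi]\le\tfrac\lambda2(1+\omega)+\iota.$$
Adding these two bounds to (5) yields $\|s^+-s(C)\|\le6\lambda(1+\omega)$. Now apply (7). ∎

### A.2 Proof of Lemma 2 (monotonicity)

Let $C=\frac1\delta\mathbf S^{-1}(K-x)$, so that
$$1+\Phi_K(x,\mathbf S)=\mathbb E\exp\big(\tfrac12\operatorname{dist}(\xi,C)^2\big).$$
If $0\notin\operatorname{int}C$, then $\operatorname{dist}(\xi,C)\ge\max\{\xi_v,0\}$ for some unit vector $v$, and the expectation is infinite. Hence $C\supseteq r\mathbb B$ for some $r>0$, and $x\in\operatorname{int}K$.

Let $C_t=\exp(t\,ee^\top)C$ for $t\ge0$. The dilation replaces $C$ by $C_t$ with $t=\log(1+\alpha)$. Let $\Pi_t$ be the Euclidean projection onto $C_t$, and define
$$\psi_t(y):=\tfrac12\|y\|^2-\tfrac12\operatorname{dist}(y,C_t)^2=\max_{v\in C_t}\Big\{\langle y,v\rangle-\tfrac12\|v\|^2\Big\}.$$
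Then
$$\mathbb E\exp\big(\tfrac12\operatorname{dist}(\xi,C_t)^2\big)=(2\pi)^{-d/2}\int\exp(-\psi_t(y))\,dy.$$
The maximum defining $\psi_t(y)$ is attained only at $\Pi_ty$. Danskin's theorem gives
$$\nabla\psi_t(y)=\Pi_ty,\qquad\partial_t\psi_t(y)=b_t(y)\,\langle e,\Pi_ty\rangle,\quad\text{where } b_t(y):=\langle e,y-\Pi_ty\rangle.$$
Since $C_t\supseteq r\mathbb B$, we have $\psi_t(y)\ge r\|y\|-r^2/2$ and $\|\Pi_ty\|\le\|y\|$. We may therefore differentiate under the integral and integrate by parts:
$$\frac d{dt}\int\exp(-\psi_t)=\int b_t\,\partial_e\exp(-\psi_t)=-\int(\partial_eb_t)\exp(-\psi_t).$$
The map $\Pi_t$ is $1$-Lipschitz, so $b_t$ is Lipschitz and $\partial_eb_t\ge0$ almost everywhere. The integral is thus non-increasing in $t$. ∎

### A.3 Proof of Lemma 3 (one move)

Let $X=x+\delta\mathbf S\xi$. After the move, the corresponding point is
$$X^+=(1-\tau)x+\tau z+\delta(1+\tau)\mathbf S\xi=(1-\theta)X+\theta Y.$$
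Define
$$U=\tfrac1\delta\operatorname{dist}_{\mathbf S}(X,K),\qquad W=\tfrac1\delta\operatorname{dist}_{\mathbf S}(Y,K),\qquad Z=\tfrac1\delta\operatorname{dist}_{(1+\tau)\mathbf S}(X^+,K).$$
As functions of $\xi$, $Z$ is $1$-Lipschitz and $W$ is $2$-Lipschitz. Convexity of the distance gives $Z\le(1-\theta)U+\theta W$. Since $\varphi$ is convex and increasing on $[0,\infty)$, with $\varphi(0)=0$,
$$\varphi(Z)\le\varphi((1-\theta)U)+\varphi'(Z)\big(Z-(1-\theta)U\big)\le(1-\theta)\varphi(U)+\theta W\varphi'(Z).\tag{8}$$
It remains to show that $\mathbb E[W\varphi'(Z)]\le A\sigma+\eta/4$.

As $\varphi(t)\ge t^2/2$, we have $\mathbb EZ\le\sqrt{2\eta}+\eta<10^{-3}$. Hence $\mathbb P(Z>1)\le10^{-3}\le\mathbb P(\zeta>3)$. By isoperimetry,
$$\mathbb P(Z>t)\le\mathbb P(\zeta-2>t)\qquad\text{for all }t\ge1.$$
The median of $W$ is at most $2\sigma$. By isoperimetry again, $W$ is stochastically dominated by $2\sigma+2\max\{\zeta,0\}$.

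For non-negative variables with given laws, the expected product is largest under the monotone coupling. So for any $t_0\ge1$,
$$\mathbb E\big[W\varphi'(Z)\mathbf 1_{Z>t_0}\big]\le\mathbb E\big[(2\sigma+2\zeta)\,\varphi'(\zeta-2)\mathbf 1_{\zeta>t_0+2}\big]\le2(\sigma+1)\int_{t_0+2}^\infty s^2e^{2-2s}\,ds.$$
Fix an absolute $t_0\ge1$ for which the integral is at most $\eta/8$. The event $Z\le t_0$ contributes at most $\varphi'(t_0)\sigma$. Taking expectations in (8) proves the lemma with $A=\varphi'(t_0)+1$. ∎

## B Convergence Proofs

### B.1 Proof of Theorem 1 (intersections)

Call a repair *kept* if it is run in line 4 of Algorithm 1. In the analysis we assign $V=\infty$ to a repair that reports failure. Steps 1 and 2 hold for every outcome of the random choices.

**Step 1: epochs.** By line 2 of Algorithm 2, every cut retains $K_j$. So $P$ always contains the feasible set, and in particular $\frac1d\mathbb B$.

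Within an epoch, every target satisfies $\langle c,z\rangle\le\ell\le u$, so $\langle c,x\rangle\le u$. A returned point thus has value at most the optimum plus $\varepsilon$. It lies in $P^0$ by convexity.

Each completed epoch multiplies $\Delta$ by at most $3/4$. Indeed, if the level was raised, then $\operatorname{low}(P)>u-\frac34\Delta$. If it was not, then at the end
$$\langle c,x\rangle\le\ell+(1-\tau)^T\tfrac\Delta2\le u-\tfrac\Delta4.$$
Initially $\Delta\le4$, so the number of epochs is at most some $J=O(\log(1/\varepsilon))$.

**Step 2: total progress.** We track $w=w(Q,\mathbf S)$, whose initial value is at most $20d$. Suppose that $N$ dilations have been kept so far, and that $w\le M$ held before each of them. The width changes as follows.

- A cut followed by a dilation increases $w$ by at most $1$, by Lemma 1. A cut alone does not increase it.
- A move divides $w$ by $1+\tau$, and $8\le(1+\tau)^T\le e^4$.
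- Changes of level increase $w$ at most once per epoch, by a factor of at most $3$. We count the change at the end of an epoch as part of that epoch, and treat a raise together with the cut that triggered it.

To verify the last item, suppose that $\ell=u-\Delta/2$ and that some $y\in P$ has $\langle c,y\rangle\le u-\frac34\Delta$. By convexity,
$$P\cap\{v:\langle c,v\rangle\le u\}\subseteq y+3(Q-y).$$
If the level is raised, apply this inclusion to the body just before the triggering cut, which is not followed by a dilation. The next epoch then starts at a level no higher than $u$. If the level is not raised, apply the inclusion at the end of the epoch.

Let $w_i$ be the width at the start of epoch $i$, and $N_i$ the number of dilations kept in it. Then $w_{i+1}\le3(w_i/8+N_i)$, which gives $\sum_iw_i\le2w_1+5N$. The sum of all increases of $w$ is at most
$$N+2\sum_i(w_i+N_i)\le4w_1+13N.$$
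Consequently,
$$\text{both }w\text{ and the sum of all its decreases are at most }100d+13N.\tag{9}$$

Next we bound $N$. Just after a dilation, $\operatorname{low}(P)\le\ell_0\le\ell-\varepsilon/4$. If $y$ minimizes the objective over $P$, then $Q$ contains the ball
$$\Big(1-\frac\varepsilon{16}\Big)y+\frac\varepsilon{16d}\mathbb B.$$
Also $\mathbb E\|\mathbf S^{-\top}\xi\|\ge\frac12\|\mathbf S^{-1}\|_{\rm op}\ge\frac12|\det\mathbf S|^{-1/d}$. So just after the $N$-th dilation,
$$M+1\ge w\ge\frac\varepsilon{32d}|\det\mathbf S|^{-1/d}\ge\frac\varepsilon{32d}(1+\alpha)^{N/d}e^{-4J}.$$
This gives $N=O(\lambda^2d(\Lambda+\log M))$, with a constant independent of $C_0$. For $C_0$ large enough, (9) now shows that $w\le M$ before the next dilation too. By induction, these bounds hold throughout the run, and
$$N=O(\lambda^2d\Lambda).$$

During a repair the norm $\|\cdot\|_{\mathbf S}$ only increases. By Lemma 1, a finite output $V$ is at most the sum of the non-negative numbers $1+12\lambda(w-w^++1)$ over the dilations of that repair. At most $J+1$ kept repairs have $V=\infty$. Using (9) and $m\le d$,
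$$\sum_{\text{kept repairs}}\min\{V,m\}\le\mathcal V\tag{10}$$
for a deterministic number $\mathcal V=O(\lambda^3d\Lambda)$.

**Step 3: number of calls.** Condition on the state after line 3 of an iteration. Let $V_j$ be the output of a complete run of Repair$(j)$ from this state, and put
$$\overline V=\sum_jp_j\,\mathbb E\min\{V_j,m\}.$$
The iteration contributes $(1-\theta)\overline V$ in expectation to the sum (10).

An audit without a move requires $\sum_jp_j\min\{V_j,m\}>\beta$, because $p_jm\ge1/2>\beta$ for each $j$. By Markov's inequality, the iteration is such an audit with probability at most $\theta\overline V/\beta$. Summing over iterations, the expected number of audits without a move is at most
$$\frac{\theta\,\mathcal V}{(1-\theta)\beta}\le\frac{\mathcal V}{m\beta}.$$

There are at most $JT=O(m\sqrt d\,\Lambda)$ moves. The expected number of iterations that reach line 3 is $2m$ times the expected number of audits. An audit makes $O(m)$ tests, and a kept repair makes one test more than its number of dilations. Each test costs $k=O(\lambda^2)$ calls. The expected number of calls is therefore
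$$O\Big(k\Big(\lambda^2d\Lambda+mJT+\frac{\mathcal V}\beta\Big)\Big)=O\Big(\lambda^2m^2\sqrt d\,\Lambda+\lambda^5d\,\Lambda\log(2m)\Big).$$
Since $\lambda^2=O(\log(d\Lambda))$, this is the claimed bound. For $C_0$ large enough it is at most $M^2$.

**Step 4: exceptional events.** Call a test *misleading* if it passes although $\mathbb P(Y(\xi)\notin K_j)>\eta_0$. Call a draw $\xi$ in a test of $K_j$ *atypical* if $\Phi_{K_j}(x,\mathbf S)\le\eta$ and
$$\operatorname{dist}_{\mathbf S}(x+\delta\mathbf S\xi,K_j)>\delta\lambda\quad\text{or}\quad\|\xi\|>\lambda\sqrt d.$$
Given the past, a test is misleading with probability at most $(1-\eta_0)^k\le e^{-\lambda^2}$. A draw is atypical with probability at most $2e^{-\lambda^2/2}+e^{-\lambda^2/4}$, by Markov's inequality and concentration. Both bounds are below $M^{-20}$.

By Step 3, with probability at least $0.99$ neither event ever occurs, including inside audits. We assume this from now on.

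**Step 5: the scores stay bounded.** Let $\Gamma=\log\sum_je^{q_j}$, which is initially $\log m$. At a move, the condition $\sum_jp_jV_j\le\beta$ implies
$$\frac{\theta V_j}\beta\le1\ \text{ for all }j,\qquad\sum_je^{q_j-\Gamma}V_j\le2\beta.$$
Since $e^s\le1+2s$ on $[0,1]$, adding $\theta V_j/\beta$ to each $q_j$ increases $\Gamma$ by at most $4\theta$. After the scores are multiplied by $1-\theta$, Hölder's inequality gives
$$\Gamma^+\le(1-\theta)(\Gamma+4\theta)+\theta\log m.$$
By induction, $q_j\le\Gamma\le4+\log m$ at all times.

**Step 6: the margins persist.** We claim that for every $j$, at all times,
$$\Phi_{K_j}(x,\mathbf S)\le\frac\eta2+2A\beta q_j\le\eta.\tag{11}$$
The second inequality follows from Step 5 and the choice of $\beta$.

Initially the rescaled set $\frac1\delta\mathbf S^{-1}K_j$ contains $10\sqrt d\,\mathbb B$. By concentration, the distance from $\xi$ to this set exceeds $t$ with probability at most $e^{-(t+9)^2/2}$. Hence
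$$\Phi_{K_j}\le\int_0^\infty te^{t^2/2}e^{-(t+9)^2/2}\,dt\le e^{-40}<\frac\eta2.$$
By Lemma 2, dilations preserve (11), both in kept repairs and in the copies made by audits.

Now consider a move from the state $(x,\mathbf S)$ with target $z$. Suppose that the audit's run of Repair$(j)$ made $n$ dilations and ended with matrix $\mathbf S'$ and target $z'$. Let $Y'(\xi)$ be the point (4) for $(x,z',\mathbf S')$.

The last test was not misleading, so $U=\frac1\delta\operatorname{dist}_{\mathbf S}(Y'(\xi),K_j)$ vanishes with probability at least $1-\eta_0$. The function $U$ is $2$-Lipschitz. The Cauchy–Schwarz and Poincaré inequalities give
$$(\mathbb EU)^2\le\eta_0\,\mathbb EU^2\le\eta_0\big(4+(\mathbb EU)^2\big),$$
so $\mathbb EU\le3\sqrt{\eta_0}=\eta/(4A)$.

The matrix $\mathbf S^{-1}\mathbf S'$ is a product of $n$ contractions, each within $\alpha$ of $\mathbf I$ in Frobenius norm. Thus $\|\mathbf I-\mathbf S^{-1}\mathbf S'\|_F\le n\alpha$. Comparing $Y(\xi)$ with $Y'(\xi)$ yields
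$$\sigma:=\tfrac1\delta\mathbb E\operatorname{dist}_{\mathbf S}(Y(\xi),K_j)\le\frac\eta{4A}+\|z-z'\|_{\mathbf S}+2n\alpha\le\frac\eta{4A}+V_j.$$
Since $\theta V_j\le\beta$, we have $\theta\sigma\le\eta$. By Lemma 3, after the move
$$\Phi_{K_j}\le(1-\theta)\Big(\frac\eta2+2A\beta q_j\Big)+\theta\Big(\frac\eta2+AV_j\Big)\le\frac\eta2+2A\beta(1-\theta)\Big(q_j+\frac{\theta V_j}\beta\Big).$$
This is (11) with the updated score. By Lemma 2, $x$ belongs to every $K_j$ throughout the run.

**Step 7: failure is never reported.** Let $Y=Y(\xi)$ be rejected by $K_j$ with normal $a$, where $\|\mathbf S^\top a\|=1$. Write
$$Y=(1-\delta)X+\delta Z,\qquad X=x+\delta\mathbf S\xi,\quad Z=z+2\delta\mathbf S\xi.$$
By (11) and Step 4, some point of $K_j$ is within $\delta\lambda$ of $X$ in the norm $\|\cdot\|_{\mathbf S}$. Since $a$ separates $Y$ from $K_j$, we get $\langle a,X-Y\rangle\le\delta\lambda$, that is, $\langle a,X-Z\rangle\le\lambda$. Hence
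$$\langle a,Y-z\rangle=(1-\delta)\langle a,X-Z\rangle+2\delta\langle\mathbf S^\top a,\xi\rangle\le\lambda+2\delta\|\xi\|\le3\lambda.$$
So no failure occurs. By Step 3 the algorithm stops almost surely, and by Steps 1 and 6 its output is feasible and $\varepsilon$-optimal. ∎

### B.2 Proof of Theorem 2 (finite sums)

Let $m'=\min\{m,\lceil d^{1/4}\rceil\}$. Split the indices into non-empty groups $\mathcal I_1,\dots,\mathcal I_{m'}$ of size at most $\lceil m/m'\rceil$. Query every $g_j$ once at $0$, and define
$$\bar g_i(x)=\frac1{H|\mathcal I_i|}\sum_{j\in\mathcal I_i}\big(g_j(\rho x)-g_j(0)\big).$$
Then $|\bar g_i|\le1$ on $\mathbb B$. In dimension $d'=d+m'\le2d$, with variables $(x,t)$, set
$$K_i=\{(x,t):\bar g_i(x)\le2+t_i\},\qquad P^0=\tfrac1\rho\mathcal X\times[-3,1]^{m'},\qquad\langle c,(x,t)\rangle=\sum_i\frac{|\mathcal I_i|}m\,t_i.$$

Assumption 1 holds. Each $K_i$ contains the unit ball, $P^0$ contains the ball of radius $1/d'$, the objective varies by $4$, and $w(P^0)\le\sqrt d+2m'\le2d'$.

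For a given $x\in\frac1\rho\mathcal X$, the least feasible objective value is $(g(\rho x)-g(0))/H-2$. So an $\varepsilon$-optimal feasible pair $(x,t)$ gives $g(\rho x)-\min_{\mathcal X}g\le\varepsilon H$.

A call to the oracle of $K_i$ needs one value and one subgradient of $\bar g_i$, which costs at most $\lceil m/m'\rceil$ original calls. Since $m'^2\sqrt{d'}=O(d)$, Theorem 1 bounds the expected total by
$$m+O\big(\lceil m/m'\rceil\,d\,\Lambda\log^4(d\Lambda)\big)=O\big((d+md^{3/4})\,\Lambda\log^4(d\Lambda)\big).\qquad∎$$

### B.3 Proof of Corollary 1 (proximal oracles)

Let $\gamma=\varepsilon/G^2$, $x_j=\operatorname{prox}_{\gamma g_j}(x)$ and $x_0=\operatorname{prox}_{\gamma R}(x)$. The Moreau envelope
$$g_j^\gamma(x)=g_j(x_j)+\frac1{2\gamma}\|x-x_j\|^2$$
and its gradient $(x-x_j)/\gamma$ cost one call. The envelope is convex and $\frac1\gamma$-smooth, it satisfies $g_j^\gamma\le g_j$, and $\|\nabla g_j^\gamma(x^*)\|\le G$. The same holds for $R^\gamma$. Also $\|\nabla f(x^*)\|\le2G$.

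The functions $f+g_j^\gamma+R^\gamma$ therefore satisfy the hypothesis of Theorem 2 on $\mathcal X=\rho\mathbb B$, with
$$H=\rho\,(4G+2L\rho+4\rho/\gamma).$$
Let $F^\gamma$ be their average. Applying Theorem 2 with relative accuracy $\min\{\varepsilon/H,1/2\}$ gives, within the stated number of calls, a point $x$ with
$$F^\gamma(x)\le F^\gamma(x^*)+\varepsilon\le F(x^*)+\varepsilon.$$
This proves the claim about function values.

The subgradient inequality and Young's inequality give
$$g_j^\gamma(x)\ge g_j(x^*)+\langle y_j^*,x-x^*\rangle-\gamma G^2+\frac1{4\gamma}\|x-x_j\|^2,$$
and likewise for $R^\gamma$. Summing and using the optimality condition, we get
$$D_f(x,x^*)+\frac1{4\gamma}\Big(\|x-x_0\|^2+\frac1m\sum_{j=1}^m\|x-x_j\|^2\Big)\le\varepsilon+2\gamma G^2=3\varepsilon.$$
The other two claims follow. ∎

### B.4 Proof of Theorem 3 (deterministic methods)

We adapt the resisting oracle of [2]. To save dimensions, each new direction is made orthogonal to the history of only about $\sqrt m$ terms.

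Let $s=\lfloor\sqrt m\rfloor$ and let $N\le ds/20$ bound the number of calls. The *points of $j$* are the query points and proximal outputs of the calls answered for $g_j$ so far. Fix a unit vector $v_0$. Start with $g_1(x)=|1-\langle v_0,x\rangle|$ and all other terms equal to zero. Calls are answered using the current functions.

The adversary works in rounds. Round $r$ has $s$ *candidate* indices, whose points at the start of the round are orthogonal to $v_{r-1}$. In round $1$ the candidates are arbitrary. The round ends when the method calls the last candidate $j$ that it has not yet called in this round. Before answering that call, the adversary does the following.

1. It takes the $s$ least-called indices other than $j$ as the next candidates.
2. It picks a unit vector $v_r$ orthogonal to $v_0,\dots,v_{r-1}$, to the points of $j$, and to the points of the next candidates.
3. It adds $|\langle v_{r-1}-v_r,x\rangle|$ to $g_j$.

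The new term is non-negative and vanishes at all earlier points of $j$. Earlier values, subgradients and proximal outputs therefore remain correct.

When the method outputs $\hat x$, some candidate has not been called in the current round. The adversary closes the round with this candidate, and chooses the last vector $v_r$ orthogonal to $\hat x$ as well.

These choices are possible. When selected, a set of candidates has at most $2sN/(m-1)\le d/5$ points in total. The same bound applies to the points of $j$, which has not been answered since it was selected. Every completed round contains at least $s$ calls, so $r\le d/20+1$. There are thus at most $0.45d+2<d$ orthogonality constraints.

By the triangle inequality,
$$\sum_jg_j(\hat x)=|1-\langle v_0,\hat x\rangle|+\sum_{i=1}^r|\langle v_{i-1}-v_i,\hat x\rangle|\ge|1-\langle v_r,\hat x\rangle|=1.$$
All terms vanish at $v_0+\dots+v_r\in\sqrt d\,\mathbb B$. Each $g_j$ is $2\sqrt d$-Lipschitz, so $H=2d$ is valid. The error is at least $1/m=H/(2dm)$. ∎
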